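\documentclass[parskip=half]{scrartcl}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\tr}{tr}
\newcommand{\T}{^{\mathsf{T}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bB}{\boldsymbol{B}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\by}{\boldsymbol{y}}

\title{Deterministic Approximation of the Square-Lattice Potts Partition Function at All Temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic fully polynomial-time approximation scheme for the partition function of the ferromagnetic $q$-state Potts model on an $n\times n$ box, for every $q$ and every temperature. The boundary is free at and above the critical temperature, and wired at and below it. The exponent of the running time is an absolute constant. In particular, the scheme covers the critical three- and four-state models, whose correlation length is infinite. It also applies to the random-cluster model with any real $q\geq4$ and with $q=4\cos^2(\pi/m)$. The method solves for all the boundary vectors of a transfer matrix calculation at once, in matrix product form. We prove that these vectors have logarithmic R\'enyi entanglement, uniformly in the temperature, by comparing random-cluster partition functions on discrete cones.
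\par\vskip\baselineskip\noindent
\textbf{Keywords:} approximate counting, random-cluster model, matrix product states, normalizing constants
\par\vskip\baselineskip\noindent
\textbf{MSC2020 subject classifications:} Primary 68W25, 82B20; Secondary 60K35, 15A69
\end{abstract}

\section{Introduction}

In this article we show that the partition function of the ferromagnetic Potts model on a square box can be approximated deterministically in polynomial time, however close the temperature is to the critical one. We make two contributions. The first is a contraction scheme for transfer matrices whose cost is controlled by two properties of the exact, untruncated calculation. The second is a proof that the Potts model has both properties. That proof makes no use of exponential decay of correlations, and it treats continuous and discontinuous phase transitions in the same way.

We work with the random-cluster form of the model. For a finite graph $G=(V,E)$, and parameters $q\geq1$ and $v>0$, let
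\[
Z(G)=\sum_{\omega\subseteq E}v^{|\omega|}q^{\kappa(\omega)},\qquad
\phi_G(\omega)=\frac{v^{|\omega|}q^{\kappa(\omega)}}{Z(G)},
\]
where $\kappa(\omega)$ counts the connected components, or \emph{clusters}, of $(V,\omega)$. The edges in $\omega$ are called \emph{open}. For integer $q$, $Z(G)$ is the Potts partition function at inverse temperature $\log(1+v)$. On $\Z^2$ the critical point is $v=\sqrt q$ \citep{bdc}. We write $G_n$ for the grid graph on $\{1,\dots,n\}^2$ and $Z_n=Z(G_n)$. The \emph{wired} partition function $Z_n^w$ is that of $G_n$ with all its boundary vertices identified. We seek a fully polynomial-time approximation scheme (FPTAS), that is, a deterministic algorithm that achieves relative error $\varepsilon$ in time polynomial in $n$ and $1/\varepsilon$. For $q=2$ the classical Pfaffian formula gives the exact answer. For $q>2$ the approximation problem on general graphs is \#BIS-hard \citep{gj}, and two lines of work have exploited the structure of the lattice.

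The first is Markov chain Monte Carlo. Suitable chains on square boxes mix rapidly for each fixed $v\neq\sqrt q$ \citep{ullrich,bs}. At the critical point, \citet{gl18,gl20} obtain polynomial mixing for $q=3$, and mixing time $n^{O(\log n)}$ for $1<q\leq4$. These results lead to randomized approximations.

The second is deterministic and reduces the calculation to regions of logarithmic size. \citet{abmp} approximate in this way the free energy of the planar Potts model at each non-critical temperature. \citet{hpr} obtain an FPTAS at low temperature from contour expansions. The result closest to ours is that of \citet{bchpt}. For sufficiently large $q$, in any dimension, they give an FPTAS on all simply connected regions, with free boundary at and above the critical temperature and wired boundary at and below it. Such methods need a finite correlation length, and the exponent of their running time depends on it. They do not reach the critical point for $q\leq4$, where the correlation length is infinite \citep{dst}. To our knowledge, the existence of an FPTAS has remained open for the critical three- and four-state models, and for temperatures that approach the critical one as $n$ grows.

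We settle this question for square boxes. Theorem~\ref{thm:main} gives a single FPTAS for $Z_n$ when $v\leq\sqrt q$, and for $Z_n^w$ when $v\geq\sqrt q$, for every $q$ in the set
\[
\mathcal J=\{4\cos^2(\pi/m):m=3,4,\dots\}\cup[4,\infty).
\]
This set contains all positive integers, and infinitely many values at which the transition is continuous.

In outline, we sweep the box one diagonal at a time. The partial sums form vectors of exponential length, which we store as matrix product states. Compression is accurate if the singular values of these vectors decay polynomially, and errors remain small if products of transfer matrices amplify them only polynomially. We turn both requirements into inequalities between partition functions of graphs that differ by cutting and regluing, and these in turn into lower bounds on the probability of a dual path. Section~\ref{sec:transfer} sets up the transfer matrices, Section~\ref{sec:scheme} describes the scheme, and Section~\ref{sec:theory} proves the guarantees. The percolation estimates are proved in Appendix~\ref{app:lemmas}.

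\section{Transfer matrix methods}
\label{sec:transfer}

We use the path representation of the Temperley--Lieb algebra \citep{jones,pasquier}, which handles all $q\in\mathcal J$ together. Section~\ref{ssec:path} recalls it, Section~\ref{ssec:diag} applies it to the box, and Section~\ref{ssec:lit} discusses related work. Throughout, $|x|$ is the Euclidean norm of a vector, $\|A\|$ is the operator norm of a matrix, and $\|A\|_p$ is the $\ell^p$ norm of its singular values.

\subsection{The path representation}
\label{ssec:path}

Let $[0]=0$, $[1]=1$ and $[h+1]=\sqrt q\,[h]-[h-1]$. If $q=4\cos^2(\pi/m)$, then $[h]=\sin(\pi h/m)/\sin(\pi/m)$, and we call $1,\dots,m-1$ the \emph{heights}. If $q\geq4$, all positive integers are heights. In both cases every height $h$ satisfies
\begin{equation}
\label{eq:heights}
[h]\geq1,\qquad \sum_{\text{heights }h'=h\pm1}[h']=\sqrt q\,[h].
\end{equation}
This is the only place where we need $q\in\mathcal J$ rather than $q\geq1$. Let $V_\ell$ be the Euclidean space whose orthonormal basis consists of the paths of heights $(h_0,\dots,h_\ell)$ with $h_0=1$ and steps $\pm1$. On each such space let $W$ denote multiplication by $[h_\ell]$, so that $W\succeq I$.

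A \emph{tangle} is a plane graph drawn in a horizontal strip. Its vertices on the upper and lower sides of the strip are called \emph{terminals}. Its edges may have individual weights $v_e$. Some edges may be \emph{wires}, which have weight $1$ and are always open, so that their ends act as one vertex. The product $GH$ places $G$ above $H$ and identifies the terminals between them, and $G\T$ is $G$ reflected upside down. If $G$ has equally many upper and lower terminals, its \emph{closure} $\overline G$ is the graph obtained by identifying them in order. The following facts are standard, and Appendix~\ref{app:path} verifies them in our normalization.

\begin{proposition}
\label{prop:rep}
To each tangle $G$ with $i$ upper and $j$ lower terminals one can assign a matrix $\rho(G):V_{2j}\to V_{2i}$ that preserves the last height of a path and has the following properties.
\begin{enumerate}
\item[(a)] $\rho(GH)=\rho(G)\rho(H)$, $\rho(G\T)=\rho(G)\T$ and $W\rho(G)=\rho(G)W$.
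\item[(b)] If $i=j$, then $\tr(W\rho(G))=Z(\overline G)$.
\item[(c)] Let $G'$ be obtained by moving the lower terminals around the right of $G$ to the upper side. Arrange the vector $\rho(G')$ as a matrix, with rows indexed by the first $2i$ steps and columns by the last $2j$ steps. Up to relabelling and zero rows and columns, this matrix is $W^{1/2}\rho(G)$.
\item[(d)] $\rho(G)$ is unchanged if a vertex is split into two joined by a wire, or if an edge of weight $v$ is replaced by two adjacent parallel edges of weight $\sqrt{1+v}-1$.
\end{enumerate}
\end{proposition}

\subsection{The diagonal transfer matrices}
\label{ssec:diag}

Let $D_k=\{(i,k+1-i):1\leq i\leq k\}$. Let $\Delta_k$ be the triangular subgraph of $\Z^2$ induced by $D_1\cup\dots\cup D_k$, viewed as a tangle with upper terminals $D_k$ and no lower terminals. Define $\psi_k=\rho(\Delta_k)$. This vector is supported on paths that end at height $1$. Let $T_k$ be the restriction to such paths of the matrix of the tangle formed by the edges between $D_k$ and $D_{k+1}$. Since $\Delta_k\T\Delta_k$ is the grid $G_k$, Proposition~\ref{prop:rep} gives
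\begin{equation}
\label{eq:sweep}
\psi_{k+1}=T_k\psi_k,\qquad Z_k=|\psi_k|^2.
\end{equation}
We record a path by its steps, two for each terminal, and extend $\psi_k$ and $T_k$ by zero to all sequences of steps. Then $\psi_k\in(\R^4)^{\otimes k}$.

For $x\in(\R^4)^{\otimes k}$ and $1\leq j<k$, the \emph{unfolding} $x^{(j)}$ is $x$ arranged as a $4^j\times4^{k-j}$ matrix. A \emph{matrix product state} (MPS) of bond dimension $r$ is a representation $x(s_1,\dots,s_k)=X_1(s_1)\cdots X_k(s_k)$ by matrices with at most $r$ rows and columns. Matrix product operators are defined in the same way. One can add such states, take inner products, apply a matrix product operator, compute the singular value decomposition of an unfolding, and reduce the bond dimension to the largest rank of an unfolding. All of these take time polynomial in $k$ and the bond dimensions \citep{oseledets}.

The matrix $T_k$ is an explicit matrix product operator of bond dimension $O(k)$. Indeed, its tangle is a product of two layers, each made of tangles of bounded size placed side by side. One layer splits each vertex of $D_k$ using wires, and the other attaches the vertices of $D_{k+1}$. By the construction in Appendix~\ref{app:path}, the factor contributed by each small tangle depends only on its own steps and on the height to its left, which takes $O(k)$ values.

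\subsection{Related contraction methods}
\label{ssec:lit}

Truncated transfer matrix calculations have a long history in statistical physics, notably the corner transfer matrix methods of \citet{baxter} and \citet{no}. \citet{vc} show that logarithmic R\'enyi entropy of order less than one implies the existence of accurate MPS approximations. The expression of such entropies through partition functions on cones is the replica method \citep[see][]{cc}. \citet{gos} use a random-cluster representation to bound entanglement rigorously in the subcritical quantum Ising chain. The proof of Theorem~\ref{thm:rank} builds on these ideas.

The numerical ingredients of our scheme are also known. Solving for all time steps together in matrix product form appears in \citet{dko}. Iterations with thresholded singular values, whose ranks are controlled by the exact solution, are analysed by \citet{bachmayr}. Section~\ref{sec:scheme} gives an elementary variant with the polynomial bounds that we need. The main new results are the two estimates of Section~\ref{sec:theory}.

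\section{The approximation scheme}
\label{sec:scheme}

For $\delta>0$, let $\Pi_\delta x$ be the result of deleting the singular values smaller than $\delta$ from the $j$th unfolding of the current vector, successively for $j=1,\dots,k-1$. This operation may move $x$ a long way, but it cannot move it much further from a vector whose singular values decay.

\begin{proposition}
\label{prop:trunc}
Let $x,y\in(\R^4)^{\otimes k}$, with $\|y^{(j)}\|_{8/5}\leq M$ for all $j$. Then every unfolding of $\Pi_\delta x$ has rank at most $|x|^2/\delta^2$, and
\[
|\Pi_\delta x-y|^2\leq|x-y|^2+k(2M)^{8/5}\delta^{2/5}.
\]
\begin{proof}
Step $j$ applies an orthogonal projection to the last $k-j$ tensor factors. Hence it increases neither the norm nor the ranks of earlier unfoldings, which gives the rank bound. Suppose that it changes $z$ into $z-e$. Since $e$ is orthogonal to $z-e$,
\[
|z-e-y|^2=|z-y|^2-|e|^2+2\langle e,y\rangle.
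\]
The singular values of $e^{(j)}$ are below $\delta$, so H\"older's inequality gives $\langle e,y\rangle\leq M\|e^{(j)}\|_{8/3}\leq M\delta^{1/4}|e|^{3/4}$. For $c,t\geq0$ we have $ct^{3/4}-t^2\leq c^{8/5}$, because the left side is negative when $t>c^{4/5}$. Take $c=2M\delta^{1/4}$ and sum over $j$.
\end{proof}
\end{proposition}

Truncating after each step of \eqref{eq:sweep} would lead to an error bound involving the product of the norms $\|T_k\|$, which may be far too large. We therefore treat \eqref{eq:sweep} as a single linear system, whose condition number involves only norms of products.

\begin{theorem}
\label{thm:scheme}
Assume that, for a known $K\geq1$:
\begin{itemize}
\item[(Stable)] $\|T_{b-1}\cdots T_a\|\,|\psi_a|\leq K|\psi_b|$ for $1\leq a<b\leq n$;
\item[(LowRank)] $\|\psi_k^{(j)}\|_{8/5}\leq K|\psi_k|$ for $1\leq j<k\leq n$.
\end{itemize}
Then $|\psi_n|$ can be computed deterministically, with relative error $\varepsilon\leq1/2$, in a number of operations polynomial in $n$, $K$ and $1/\varepsilon$.
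\begin{proof}
We compute estimates $c_k$ of $|\psi_k|$ in turn, starting from $c_1=\sqrt q$. Suppose that $c_1,\dots,c_m$ are each correct within a factor $2$. Put $y_k=\psi_k/c_k$ and $M_k=c_kT_k/c_{k+1}$. The vector $\by=(y_1,\dots,y_m)$ solves $\bB\by=\bb$, where $\bb=(y_1,0,\dots,0)$ and
\[
(\bB\bx)_1=x_1,\qquad(\bB\bx)_{k+1}=x_{k+1}-M_kx_k.
\]
By (Stable), $\|M_{b-1}\cdots M_a\|\leq4K$. These products and the identity are the nonzero blocks of $\bB^{-1}$, so $\|\bB\|\leq5K$ and $\|\bB^{-1}\|\leq4Kn$. The spectrum of $I-\bB\T\bB/(25K^2)$ therefore lies in $[0,1-\gamma]$, with $\gamma=(400K^4n^2)^{-1}$.

Starting from $\bx=0$, iterate
\[
\bx\leftarrow\Pi_\delta\Big(\bx-\frac{\bB\T(\bB\bx-\bb)}{25K^2}\Big),
\]
where $\Pi_\delta$ acts on each block. Let $e_s$ be the value of $|\bx-\by|^2$ after $s$ iterations. By (LowRank), Proposition~\ref{prop:trunc} applies with $M=2K$, so
\begin{equation}
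\label{eq:rec}
e_0\leq4n,\qquad e_{s+1}\leq(1-\gamma)e_s+n^2(4K)^{8/5}\delta^{2/5}.
\end{equation}
Put $\eta=\varepsilon/(2K)$, and choose $\delta$ with $1/\delta$ polynomial so that the last term is at most $\gamma\eta^2/2$. After $\lceil\gamma^{-1}\log(8n/\eta^2)\rceil$ iterations we have $|\bx-\by|\leq\eta$. Then $c_{m+1}=c_m|T_mx_m|$ satisfies
\[
\big|c_{m+1}-|\psi_{m+1}|\big|\leq c_m\|T_m\|\eta\leq2K\eta\,|\psi_{m+1}|=\varepsilon|\psi_{m+1}|,
\]
which continues the induction. Finally, $e_s\leq4n+1$ throughout, so every vector passed to $\Pi_\delta$ has norm at most $5\sqrt n$. All blocks of all iterates thus have bond dimension at most $25n/\delta^2$, and each iteration has polynomial cost.
\end{proof}
\end{theorem}

Appendix~\ref{app:bits} explains why polynomially many bits suffice for these operations.

\section{Theoretical guarantees}
\label{sec:theory}

We now state the main result. The input consists of $n$, a rational $\varepsilon>0$, a rational value of $v/\sqrt q$, and either a rational $q\geq4$ or the integer $m$ with $q=4\cos^2(\pi/m)$.

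\begin{theorem}
\label{thm:main}
There is a deterministic algorithm that, for every $q\in\mathcal J$, approximates $Z_n$ when $v\leq\sqrt q$, and $Z_n^w$ when $v\geq\sqrt q$, with relative error $\varepsilon$. Its running time is bounded by a fixed polynomial in $n$, $q$, $1/\varepsilon$ and the length of the input.
\begin{proof}
For $v\leq\sqrt q$, Theorems~\ref{thm:stable} and~\ref{thm:rank} below give (Stable) and (LowRank) with $K=(2qn)^{C'}$, for an absolute constant $C'$. The claim follows from Theorem~\ref{thm:scheme} and \eqref{eq:sweep}. For $v\geq\sqrt q$, note that the wired version of $G_{n+1}$ is the planar dual of $G_n$ with $4n$ loops added. Planar duality gives
\[
Z^w_{n+1}(v)=(1+v)^{4n}\,v^{2n(n-1)}\,q^{1-n^2}\,Z_n(q/v),
\]
which reduces this case to the first.
\end{proof}
\end{theorem}

In the rest of the section $v\leq\sqrt q$. We use the following standard properties of the model with $q\geq1$ \citep[Chapter~3]{grimmett}.
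\begin{itemize}
\item[(FKG)] Decreasing events are positively correlated under $\phi_G$.
\item[(Mon)] Given the edges outside a subgraph $H$, the edges of $H$ have the random-cluster law of $H$ with some vertices identified, or \emph{wired}. This law increases stochastically with the wiring and with $v$. In particular, $\phi_G$ dominates $\phi_H$.
\end{itemize}
Apply (FKG) in $G\cup H$ to the events that all edges outside $G$, respectively outside $H$, are closed. This gives
\begin{equation}
\label{eq:super}
Z(G)Z(H)\leq Z(G\cup H)Z(G\cap H).
\end{equation}
Also, deleting an edge divides $Z$ by a number in $[1,1+v]$, and identifying two vertices divides it by a number in $[1,q]$.

Both estimates rest on a partial converse to \eqref{eq:super}, which is a form of the usual argument for ratio mixing \citep{alexander,dst}. A \emph{neck} of $G$ is a subgraph $Q$ with two disjoint vertex sets $S^-$ and $S^+$, such that the edges of $G$ outside $Q$ meet $Q$ only in $S^-\cup S^+$. Let $\widetilde G$ be obtained by replacing $Q$ with two disjoint copies $Q^-$ and $Q^+$, and attaching the outside edges at $S^\pm$ to $Q^\pm$. Let $\cN$ be the event that no open path in $Q$ joins $S^-$ to $S^+$.

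\begin{lemma}[Cutting at a neck]
\label{lem:neck}
We have $\phi_G(\cN)\,Z(G)Z(Q)\leq Z(\widetilde G)$.
\begin{proof}
Let $\alpha$, $\alpha'$ and $\zeta$ be configurations on $Q^-$, on $Q^+$ and on the outside edges, and define
\[
g(\alpha,\alpha')=\sum_\zeta v^{|\zeta|}\,q^{\kappa_{\widetilde G}(\alpha,\alpha',\zeta)-\kappa_Q(\alpha)-\kappa_Q(\alpha')}.
\]
This function depends on $\alpha$ only through the partition that it induces on $S^-$, and on $\alpha'$ only through the partition that it induces on $S^+$. It is increasing in $\alpha'$, because an edge of $Q^+$ that merges two clusters of $\widetilde G$ also merges two clusters of $Q^+$. For independent $\alpha,\alpha'$ with law $\phi_Q$,
\[
Z(\widetilde G)=Z(Q)^2\,\mathbb E[g(\alpha,\alpha')],\qquad
\phi_G(\cN)Z(G)=Z(Q)\,\mathbb E[g(\alpha,\alpha)1_{\cN}(\alpha)].
\]
The second identity holds because, on $\cN$, the partition of $S^-\cup S^+$ is the union of the two separate partitions.

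Condition on the edges of $\alpha$ that touch the clusters of $S^-$. This determines $\cN$ and the partition of $S^-$. On $\cN$, the partition of $S^+$ is determined by the configuration on the remaining subgraph $Q'$. That configuration has law $\phi_{Q'}$, which is dominated by $\phi_Q$. Hence $\mathbb E[g(\alpha,\alpha)1_\cN]\leq\mathbb E[g(\alpha,\alpha')]$.
\end{proof}
\end{lemma}

\subsection{Stability}

Powers of a product of transfer matrices and its transpose describe a chain of overlapping squares. We cut this chain at each overlap.

\begin{theorem}
\label{thm:stable}
There is an absolute constant $C$ such that, for $1\leq a<b$,
\[
\|T_{b-1}\cdots T_a\|^2\,Z_a\leq(1+\sqrt q)^{34}a^C\,Z_b.
\]
\begin{proof}
Let $H$ be the tangle between $D_a$ and $D_b$, and let $P=H\T H$. The graph $X_t=\Delta_a\T P^t\Delta_a$ is the union in $\Z^2$ of the squares $G_b+i(b-a)(1,1)$, $0\leq i<t$. Since $\rho(P)$ is positive semidefinite and $W\succeq I$,
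\begin{equation}
\label{eq:chain}
\|T_{b-1}\cdots T_a\|^{2t}\leq\tr\big(W\rho(P)^t\big)=Z\big(\overline{P^t}\big)\leq Z(P^t)\leq Z(X_t).
\end{equation}
Translate $X_{t+1}$ so that its last square is $G_b$. This square meets the union of the others, which is a copy of $X_t$, in $Q=G_a$. Let $G$ be $X_{t+1}$ without the two edges $\{(1,a),(1,a+1)\}$ and $\{(a,1),(a+1,1)\}$. Then $Q$ is a neck of $G$, with
\begin{equation}
\label{eq:sides}
S^-=\{(x,y)\in Q:\min(x,y)=1\},\qquad S^+=\{(x,y)\in Q:\max(x,y)=a\}\setminus S^-.
\end{equation}
The graph $\widetilde G$ is the disjoint union of $X_t$ and of $G_b$ less two edges. Lemma~\ref{lem:corner} gives $\phi_G(\cN)\geq(1+\sqrt q)^{-32}a^{-C}$. By Lemma~\ref{lem:neck},
\[
Z(X_{t+1})Z_a\leq(1+\sqrt q)^2Z(G)Z_a\leq(1+\sqrt q)^{34}a^C\,Z(X_t)Z_b.
\]
Iterate this inequality, take $t$th roots in \eqref{eq:chain}, and let $t\to\infty$.
\end{proof}
\end{theorem}

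\subsection{Low-rank structure}

The next result says that the R\'enyi entropy of order $4/5$ of $\psi_k/|\psi_k|$ is $O(\log(qk))$ across every cut. We factor an unfolding by cutting the triangle in two. The norms of the factors are then partition functions of a flat square and of a cone, which we glue to each other.

\begin{theorem}
\label{thm:rank}
For $1\leq j<k$ we have $\|\psi_k^{(j)}\|_{8/5}\leq2^{11}q^2k^6|\psi_k|$.
\begin{proof}
The triangle is symmetric, and so $\psi_k$ is invariant under reversal of paths (Appendix~\ref{app:path}). We may thus assume $j\leq k/2$. For $j=1$ the unfolding has rank at most $4$ and the claim is trivial, so let $\ell=j-1\geq1$.

\emph{Factorization.} Cut $\Delta_k$ along the horizontal \emph{seam} from $(1,k+1-j)$ to the \emph{apex} $(j,k+1-j)\in D_k$. Use Proposition~\ref{prop:rep}(d) to double the edges of the seam, and give one copy of each to either side. The piece above the seam is a small triangle. We view it as a tangle from the seam to the first $j$ vertices of $D_k$, with a wire at the apex, and call its matrix $L$. The piece below is a tangle from the other $k-j$ vertices of $D_k$ to the seam, with matrix $R$. By Proposition~\ref{prop:rep}(a,c), $\psi_k^{(j)}$ has the same nonzero singular values as $LW^{1/2}R$.

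Put $A=L\T L$, $B=RR\T$ and $\tau(X)=\tr(WX)$. The matrices $A$ and $WB$ are positive semidefinite, and $\tau(AB)=|\psi_k|^2$. Also $\|A\|^4\leq\tr A^4\leq\tau(A^4)$. These facts and H\"older's inequality give
\begin{equation}
\label{eq:holder}
\|\psi_k^{(j)}\|_{8/5}^2\leq\|L\|_8^2\,\|W^{1/2}R\|_2^2\leq\tau(A^4)^{1/4}\tau(B),\qquad
\tau(A^4B)\leq\tau(A^4)^{3/4}|\psi_k|^2.
\end{equation}
We will show that, with $p=2^{-8}k^{-6}(1+\sqrt q)^{-3}$,
\begin{equation}
\label{eq:glue}
\tau(A^4)\,\tau(B)\leq qp^{-2}\,\tau(A^4B).
\end{equation}
Together with \eqref{eq:holder}, this gives $\|\psi_k^{(j)}\|_{8/5}\leq\sqrt q\,p^{-1}|\psi_k|$, and the theorem follows from $1+\sqrt q\leq2\sqrt q$.

\emph{The three graphs.} The lattice lines through the apex divide $G_k$ into four quadrants. The tangle of $A$ is the quadrant with $j\times j$ vertices, and the tangle of $B$ consists of the other three. Thus $\tau(A^4)=Z(\Gamma_1)$, where $\Gamma_1$ is the grid $[-\ell,\ell]^2$. Similarly $\tau(B)=Z(\Gamma_2)$, where $\Gamma_2$ is the cone made by closing up those three quadrants, and $\tau(A^4B)$ is the partition function of a cone with seven quadrants.

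In $\Gamma_1$ and $\Gamma_2$, choose coordinates in which the apex is the origin and the seam is $\{0\}\times[0,\ell]$. The two quadrants adjacent to the seam form a rectangle $[-N_i,N_i]\times[0,\ell]$, where $N_1=\ell$ and $N_2=k-j\geq\ell$. This rectangle is attached to the rest of $\Gamma_i$ only along its bottom row. Hence $Q=[-\ell,\ell]\times[0,\ell]$ is a neck of both graphs, with
\[
S^-=Q\cap\big(\{y=0,\,x\leq0\}\cup\{x=-\ell\}\big),\qquad S^+=Q\cap\big(\{y=0,\,x\geq1\}\cup\{x=\ell\}\big).
\]
By (Mon), the law of the edges of $Q$ under $\phi_{\Gamma_i}$ is dominated by their law in the critical model on $[1-k,k]\times[0,\ell]$ with the bottom row wired. The event in Lemma~\ref{lem:confine}, with $N=k$, is decreasing and implies $\cN$. So $\phi_{\Gamma_i}(\cN)\geq p$ for $i=1,2$.

\emph{Regluing.} Form a graph $\Gamma$ from $\widetilde\Gamma_1$ and $\widetilde\Gamma_2$ by identifying the copy $Q^-$ in each with the copy $Q^+$ in the other. Inside $\Gamma$ these two graphs intersect in two disjoint copies of $Q$. Lemma~\ref{lem:neck} and \eqref{eq:super} give
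\[
p^2Z(\Gamma_1)Z(\Gamma_2)Z(Q)^2\leq Z(\widetilde\Gamma_1)Z(\widetilde\Gamma_2)\leq Z(\Gamma)Z(Q)^2.
\]
Going around $\Gamma$ from one seam, we pass through the four quadrants of $\Gamma_1$, reach the other seam, and return through the three quadrants of $\Gamma_2$. Identifying the two copies of the origin therefore turns $\Gamma$ into the cone with seven quadrants. Hence $Z(\Gamma)\leq q\,\tau(A^4B)$, which proves \eqref{eq:glue}.
\end{proof}
\end{theorem}

\section{Discussion}

We have shown that the phase transition of the square-lattice Potts model is no obstacle to deterministic approximate counting on boxes. The same argument works whatever the order of the transition, because it only asks that certain dual paths have inverse polynomial probability. The resulting exponent is large. We have not tried to optimize it, and we make no claim about practical running times.

Several cases remain open. We treat square boxes, whereas \citet{bchpt} treat general simply connected regions when $q$ is large. We do not treat a boundary condition that opposes the phase, such as a free boundary with $v>\sqrt q$. Our percolation estimates hold for every real $q\geq1$, but for $q\in(1,4)\setminus\mathcal J$ we lack the Euclidean structure on which truncation relies. Finally, our scheme solves for all diagonals together, and we do not know whether the single truncated sweep used in practice has a similar guarantee.

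\appendix

\section{Appendix on the Path Representation}
\label{app:path}

\begin{proof}[Proof of Proposition~\ref{prop:rep}]
A diagram $D$ of disjoint curves in the strip is a composition of cups and caps. We think of the entries of a path as labels of the regions between successive curves. A cup created in a region of height $h$ replaces the entry $h$ by $h,h',h$, with coefficient $([h']/[h])^{1/2}$, summed over the heights $h'=h\pm1$. A cap acts by the transposed matrix. Distant cups and caps commute. A zigzag acts as the identity, since its two coefficients are reciprocal. A closed loop gives the factor $\sqrt q$, by \eqref{eq:heights}. We therefore obtain a matrix $\pi(D)$ that depends only on the isotopy class of $D$ and preserves the last height.

For a configuration $\omega$ of a tangle $G=(V,E)$, let $D(\omega)$ be the boundary of a thin neighbourhood of $(V,\omega)$ in the strip. It has two curve ends at each terminal. Define
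\[
\rho(G)=q^{|V|/2-(i+j)/4}\sum_\omega\Big(\prod_{e\in\omega}\frac{v_e}{\sqrt q}\Big)\pi(D(\omega)),
\]
where $\omega$ ranges over the configurations in which all wires are open. Property (a) is immediate.

A nest of $2j$ cups produces the sum of all palindromic paths, each with coefficient $[h_{2j}]^{1/2}$. Applying $\rho(G)$ to the first half of these paths gives (c). Closing with the transposed nest shows that $\tr(W\pi(D))$ is $\sqrt q$ raised to the number of loops in the closure of $D$. By Euler's formula, for a closed plane graph this number is $2\kappa(\omega)+|\omega|$ minus the number of vertices. This gives (b).

For (d), the extra vertex and the wire contribute reciprocal factors. Two parallel edges of weight $w$ contribute $2w/\sqrt q+\sqrt q\,(w/\sqrt q)^2=(2w+w^2)/\sqrt q$ to the diagram in which their ends are joined.
\end{proof}

For a diagram without lower ends, each arc contributes the factor $([h']/[h])^{1/2}$, where $h'$ is the height inside the arc and $h$ is the height outside. Hence reflecting such a diagram from left to right reverses the paths and leaves their coefficients unchanged.

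\section{Appendix on Finite Precision}
\label{app:bits}

We store every MPS with rational entries. The squared singular values of an unfolding are then the eigenvalues of a product of two rational Gram matrices of polynomial size. In polynomial time they can be compared exactly with a rational $\delta^2$, and the corresponding singular vectors can be found to any polynomial number of bits. After each truncation we put the MPS in left-orthogonal form, whose entries are bounded by $\max(1,|x|)$, and round them to $b$ bits. This changes the vector by at most $2^{-b}$ times a polynomial, and prevents the bit length from growing.

The local factors of $T_k$ are explicit, and for $v\leq\sqrt q$ they are bounded by a polynomial in $q$. Rounding them to $b$ bits changes $T_k$ by at most $2^{-b}(2qn)^{O(n)}$ in norm. Also $1\leq|\psi_k|\leq(2q)^{O(n^2)}$. Thus a value of $b$ that is polynomial in $n$, $\log q$, $\log K$ and $\log(1/\varepsilon)$ makes all rounding errors negligible compared with the last term of \eqref{eq:rec}.

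\section{Technical Lemmas}
\label{app:lemmas}

Dual vertices are the faces of $\Z^2$, identified with their centres, and a dual edge is open when the edge that it crosses is closed. At $v=\sqrt q$ the dual configuration is again a random-cluster configuration with the same parameters and the dual boundary condition \citep[Chapter~6]{grimmett}. Open paths are always lattice paths, and do not pass through wirings.

We use the following result of \citet[Theorem~1]{kst}, with aspect ratio $3$. Let $\mathcal C(s,t)$ be the event that an open path crosses $[-s,s]\times[-t,t]$ from left to right. There is an increasing homeomorphism $f$ of $[0,1]$ such that
\begin{equation}
\label{eq:rsw}
\mathbb P(\mathcal C(3s,s))\geq f\big(\mathbb P(\mathcal C(s,3s))\big),\qquad s\geq1,
\end{equation}
for every positively associated bond percolation measure $\mathbb P$ that is invariant under the symmetries of $\Z^2$.

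\begin{lemma}[Separation between two corners]
\label{lem:corner}
There is an absolute constant $C$ with the following property. Let $v\leq\sqrt q$, let $G$ be a finite subgraph of $\Z^2$ containing $Q=G_a$, and let $S^\pm$ be given by \eqref{eq:sides}. Then $\phi_G(\cN)\geq(1+\sqrt q)^{-32}a^{-C}$.
\begin{proof}
By (Mon), it suffices to consider the free infinite-volume measure $\phi^0$ at $v=\sqrt q$, which is invariant and positively associated. The event $\mathcal C(3s,s)$ excludes a vertical dual crossing of $(\frac12,\frac12)+[-s,s]\times[-3s,3s]$. The dual of $\phi^0$ is the wired measure, which dominates $\phi^0$, so this dual crossing is at least as likely as $\mathcal C(3s,s)$. Hence $\phi^0(\mathcal C(3s,s))\leq1/2$. By \eqref{eq:rsw}, $\phi^0(\mathcal C(s,3s))\leq1-c$, with $c=1-f^{-1}(1/2)>0$. A path from $z+[-s,s]^2$ to the boundary of $z+[-3s,3s]^2$ crosses one of four such rectangles in the short direction. By (FKG), with probability at least $c^4$ no open path does so.

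A path in $Q$ from $S^-$ to $S^+$ has at least one edge and contains a vertex $w=(i,a+1-i)$. Its starting point is at sup-distance at least $r(w)=\min(i,a+1-i)-1$ from $w$. There are at most eight vertices $w$ with $r(w)<4$, and all their edges are closed with probability at least $(1+\sqrt q)^{-32}$. For each $s=1,2,4,\dots$ with $4s\leq a$, the vertices with $4s\leq r(w)<8s$ are covered by four boxes $z+[-s,s]^2$. If $w$ lies in such a box, the path reaches the boundary of $z+[-3s,3s]^2$. By (FKG), $\phi^0(\cN)\geq(1+\sqrt q)^{-32}c^{16\log_2a}$.
\end{proof}
\end{lemma}

A cone is not a subgraph of $\Z^2$, so it cannot be compared with $\phi^0$. We compare it instead with a rectangle that has one wired side. Let $\Lambda_{N,\ell}=[1-N,N]\times[0,\ell]$, and let $\nu_{N,\ell}$ be the random-cluster measure on it with $v=\sqrt q$ and the bottom row wired. Let $b^-$ and $b^+$ be the parts of the bottom row with $x\leq0$ and $x\geq1$. The next lemma shows that a dual path can reach a prescribed point of the wired side at polynomial cost. The idea is to find a locally lowest point of an interface, and then to place a wired row just below it.

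\begin{lemma}[Touching a wired side]
\label{lem:touch}
With $\nu_{N,N}$-probability at least $\{8N^3(1+\sqrt q)\}^{-1}$, no open path joins $b^-$ to $b^+$.
\begin{proof}
Let $F$ be the set of edges whose midpoints $(x,y)$ satisfy $|x-\frac14|\leq N^2+1$ and $|y-\frac14|\leq N$. Outside $F$, declare an edge open if and only if its midpoint has $y\leq0$. Let $\phi$ be the critical random-cluster measure on $F$ with this boundary condition. There is one infinite cluster $\mathcal V$ and one infinite dual cluster $\cU$, which we regard as vertex sets. The point reflection $z\mapsto(\frac12,\frac12)-z$ exchanges the lattice with its dual and preserves the midpoints of $F$. Composed with duality it preserves the boundary condition, and hence also $\phi$.

\emph{A low point.} This symmetry exchanges the events
\[
\{(\tfrac12,y)\in\cU\text{ for some }y\leq\tfrac12\}\quad\text{and}\quad\{(0,y)\in\mathcal V\text{ for some }y\geq0\}.
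\]
At least one of them occurs. Indeed, let $(0,y)$ be the highest vertex of $\mathcal V$ on the vertical axis. The edge above it separates $\mathcal V$ from an infinite component of its complement. It therefore lies on an infinite open dual path, and $(\frac12,y+\frac12)\in\cU$. So the first event has probability at least $1/2$.

\emph{A locally lowest point.} For a face $z$, let $J_z=\{z+(i,-1):|i|<N\}$. On the first event, start from a face $z=(\frac12,y)\in\cU$ with $y\leq\frac12$, and move to a face of $\cU\cap J_z$ for as long as this set is nonempty. Every face of $\cU$ has ordinate at least $\frac12-N$, so there are at most $N$ moves. The final face therefore lies in a fixed set of $(2N(N-1)+1)(N+1)\leq4N^3$ faces. For one face $z$ in this set,
\[
\phi(z\in\cU,\ \cU\cap J_z=\emptyset)\geq(8N^3)^{-1}.
\]

\emph{Placing the wired row.} Let $\Lambda=\Lambda_{N,N}+z-(\frac12,\frac12)$. All its edges outside the bottom row belong to $F$. Let $O$ be the event that its bottom row is open, which has positive probability. The faces just below this row are those of $J_z$.

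Condition on $\cU=U$, where $U\cap J_z=\emptyset$. An edge with exactly one adjacent face in $U$ is then open. On the edges of $F$ with no adjacent face in $U$, the dual configuration has free boundary condition, which is the smallest one. Every edge of the bottom row is of one of these two kinds, or lies outside $F$ and is open. By (Mon) for the dual, $\phi(O\mid\cU=U)\geq\phi(O)$. Summing over those $U$ that contain $z$ gives $\phi(z\in\cU\mid O)\geq(8N^3)^{-1}$.

On $O$, the event $z\in\cU$ implies that an open dual path from $z$ leaves $\Lambda$ without crossing the bottom row. This is a decreasing event that depends on the other edges of $\Lambda$. Given $O$, the law of those edges dominates their law under the translate of $\nu_{N,N}$. So under $\nu_{N,N}$ such a dual path from $(\frac12,\frac12)$ exists with probability at least $(8N^3)^{-1}$. Independently, the edge from $(0,0)$ to $(1,0)$, whose ends are wired, is closed with probability $(1+\sqrt q)^{-1}$. Together these events separate $b^-$ from $b^+$.
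\end{proof}
\end{lemma}

\begin{lemma}[Confining the separation]
\label{lem:confine}
Let $1\leq\ell\leq N$. With $\nu_{N,\ell}$-probability at least $2^{-8}N^{-6}(1+\sqrt q)^{-3}$, no open path in $\Lambda_{\ell,\ell}$ joins $b^-\cup\{x=1-\ell\}$ to $b^+\cup\{x=\ell\}$.
\begin{proof}
Write $\nu=\nu_{N,\ell}$. Consider the events that there is no open path in $\Lambda_{\ell,\ell}$ from $b^-$ to $b^+$ (event $E_1$), from $b^-$ to the right side ($E_2$), from $b^+$ to the left side ($E_3$), and from the left side to the right side ($E_4$). We must bound the probability of their intersection.

By (Mon) and Lemma~\ref{lem:touch}, $\nu(E_1)\geq\{8N^3(1+\sqrt q)\}^{-1}$. A path that violates $E_2$ and a path that violates $E_3$ together join $b^-$ to $b^+$, by planarity. Hence $E_1\subseteq E_2\cup E_3$. By the reflection $x\mapsto1-x$, both $E_1\cap E_2$ and $E_1\cap E_3$ have probability at least $\nu(E_1)/2$. By (FKG),
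\[
\nu(E_1\cap E_2\cap E_3)\geq\nu(E_1)^2/4.
\]

Now condition on all edges outside $\Lambda_{\ell,\ell}$, and on the edges that touch the clusters of the bottom row within $\Lambda_{\ell,\ell}$. This determines $E_1$, $E_2$ and $E_3$. On $E_2\cap E_3$, a path that violates $E_4$ avoids these clusters, so it crosses the rectangle $[0,\ell]\times[1,\ell]$ horizontally using unexplored edges. The unexplored subgraph can be wired only along the left and right sides of $\Lambda_{\ell,\ell}$. By (Mon), the conditional probability of such a crossing is at most the crossing probability $u$ of $[0,\ell]\times[1,\ell]$ with both vertical sides wired together.

The value of $u$ is given by the usual self-duality computation \citep[see][]{bdc}. If the two sides are wired separately, configurations without a crossing gain a factor $q$, so the crossing probability becomes $u/(u+q(1-u))$. By duality this equals $1-u$, whence $1-u=(1+\sqrt q)^{-1}$. Thus $E_4$ has conditional probability at least $(1+\sqrt q)^{-1}$ on $E_1\cap E_2\cap E_3$, and the bound follows.
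\end{proof}
\end{lemma}

\end{document}
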